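\documentclass[12pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\title{Site percolation on arbitrary planar triangulations\\ and power-law decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for site percolation with parameter $1/2$ on any finite planar triangulation of bounded degree, the length of the interface through a uniformly random edge has a tail bounded by a negative power. On any finite planar graph with degrees at most $\Delta$, the cluster of a uniformly random vertex has at least $n$ vertices with probability at most $Cn^{-c/\log(\Delta\log n)}$. This exponent has the best possible order when $\Delta\ge\log n$. Neither bound requires any symmetry of the graph. The second applies in particular to random bipolar-oriented triangulations.
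\end{abstract}

\section{Introduction}

\subsection{Percolation on planar graphs}

In \textit{site percolation} with parameter $p$, the vertices of a graph are independently colored black with probability $p$ and white otherwise. A \textit{cluster} is a maximal connected set of vertices of one color. On a planar triangulation the two colors are dual to each other, so one expects critical behavior at $p=1/2$ in great generality. Conjectures in this direction were made by Benjamini and Schramm \cite{BS} and by Benjamini \cite{Ben}.

A basic sign of critical behavior is a power-law bound on the sizes of clusters and of the interfaces between them. The usual route to such a bound is the Russo--Seymour--Welsh theory \cite{Russo,SW,Tassion,KST}, which uses symmetries of the plane. For uniformly random triangulations one can use exact enumeration instead \cite{Angel,BCM}. Neither method applies to a general triangulation.

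For general graphs the known results at $p=1/2$ are qualitative. Peled \cite{Peled} bounded the critical probability of local limits of finite planar graphs from below by a small absolute constant. Glazman, Harel, and Zelesko \cite{GHZ} proved that for $p\le1/2$ a planar graph has either no infinite black cluster or infinitely many, and deduced that $p_c\ge1/2$ for invariantly amenable unimodular planar graphs. By compactness, their theorem implies that the largest cluster at $p=1/2$ in a planar graph with $N$ vertices and bounded degrees has size $o(N)$. To our knowledge no rate was known, either for clusters or for interfaces. In this paper we give rates that hold for every graph.

\subsection{Interfaces and clusters}

From now on $p=1/2$. A \textit{triangulation} is a finite map on the sphere in which every face has three sides, with multiple edges allowed but no self-loops. We write $V$ for the vertex set, $N=|V|$, and $\Delta\ge3$ for an upper bound on the degrees.

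Each triangle has zero or two bichromatic edges. The duals of these edges therefore form disjoint cycles, the \textit{interfaces}, which we orient with black on the left. For a bichromatic edge $e$, let $\tau e$ be the next edge crossed by its interface, and let $L(e)$ be the length of that interface. For other edges put $\tau e=e$ and $L(e)=0$. For a vertex $o$, let $\cC(o)$ be its black cluster, which is empty if $o$ is white.

Our first main result (Theorem~\ref{thm:interface}) is that for a uniformly random edge $e$ of any triangulation,
\[
\P(L(e)\ge m)\le Cm^{-a},
\]
where $a>0$ and $C$ depend only on $\Delta$. The second (Theorem~\ref{thm:cluster}) is that for a uniformly random vertex $o$ of any finite planar graph,
\[
\P(|\cC(o)|\ge n)\le Cn^{-c/\log(\Delta\log n)},
\]
with absolute constants. Trees show that this exponent has the right order when $\Delta\ge\log n$. For fixed $\Delta$, the cluster bound falls short of a power law by a factor $\log\log n$ in the exponent, and we have not been able to remove this factor.

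\subsection{Peano curves}

Kenyon, Miller, Sheffield, and Wilson \cite{KMSW} study a bipolar-oriented map by following the peano curve that winds between two interlaced trees. Two features of their construction have analogues here. The segments of the curve divide the map into connected parts. The curve can also be revealed step by step, and the revealed part affects the rest only through the frontier between them.

Suppose that we could trace the peano curve of a spanning tree of a black cluster in this way, and consider a segment of length $s$. If its cluster were almost certain to be much larger than $s$, then positive association and the symmetry between the colors would make it likely that removing the segment leaves three large parts. Few disjoint segments can have this property. So at every scale a fixed fraction of the clusters would have to stop growing.

The peano curve of a cluster cannot be traced without looking far ahead, and we use two substitutes. For the first theorem we use the interface itself. Its length is not a monotone function of the colors and has no fixed ratio to the volume of the cluster, so we track length and volume together. For the second theorem we use a random walk that jumps along interfaces, which loses only logarithmic factors. The bijection of \cite{KMSW} itself is needed only in Section~\ref{sec:maps}.

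Several ingredients are adapted from earlier work. Proposition~\ref{prop:key} is a finite-volume form of the argument with alternating arcs in \cite{GHZ}. Lemma~\ref{lem:pack} is a weighted form of the trifurcation count of Burton and Keane \cite{BK}. Lemma~\ref{lem:depth} uses color switching as in \cite{ADA}, and Lemma~\ref{lem:planar}(b) uses the sampling method of Clarkson and Shor \cite{CS}.

\subsection{Outline}

In Section~\ref{sec:cut} we study what is left of a cluster when an explored part is removed. Section~\ref{sec:interface} treats interfaces and Section~\ref{sec:cluster} treats clusters. These two sections are independent of each other. In Section~\ref{sec:maps} we apply the results to random planar maps.

\section{Cutting a cluster}\label{sec:cut}

\subsection{Planarity}

Let $\chi$ be the smallest power of $2$ that exceeds $18\Delta$.

\begin{lemma}\label{lem:planar}
\textup{(a)} Let $S$ be a nonempty connected set of vertices of a triangulation, and let $W$ be a component of $V\setminus S$. The edges between $W$ and $S$ are dual to a single cycle, and the vertices of $S$ adjacent to $W$ form a connected set.

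\textup{(b)} Consider a planar bipartite graph with parts $X$ and $Y$, in which the vertices of $Y$ have degree at most $\Delta$. Then $X$ can be split into $\chi$ classes so that no two vertices of a class have a common neighbor.
\end{lemma}

\begin{proof}
(a) Both $W$ and $V\setminus W$ are connected, so the edges between them form a minimal cut, which is dual to a cycle. Consecutive edges of this cycle lie on a common triangle, so their endpoints in $S$ are equal or adjacent.

(b) Let $X'\subseteq X$, and keep each vertex of $X'$ independently with probability $1/\Delta$. Join two kept vertices if they are the only kept neighbors of some $y\in Y$. This gives a simple planar graph, whose expected number of edges is at most $3|X'|/\Delta$. A pair with a common neighbor is joined with probability at least $\Delta^{-2}(1-1/\Delta)^{\Delta-2}\ge1/(3\Delta^2)$. So $X'$ contains at most $9\Delta|X'|$ such pairs. Every nonempty $X'$ thus has a vertex in at most $18\Delta$ of them, and the classes can be chosen greedily.
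\end{proof}

\subsection{Remainders}

Let $\cC$ be a finite connected graph and $B$ a nonempty connected set of its vertices. For $k\ge1$, define the \textit{remainder}
\[
R_k(B)=|\cC|-(\text{total size of the $k$ largest components of $\cC\setminus B$}),
\]
where all components are used if there are fewer than $k$. Then $|B|\le R_k(B)\le|\cC|$, and $R_k(B)$ is nonincreasing in $k$. It is nondecreasing in $B$, because for $B\subseteq B'$ each component of $\cC\setminus B'$ lies in a component of $\cC\setminus B$.

Suppose that the vertices of $\cC$ carry nonnegative weights. For $v>0$, call $B$ \textit{$v$-branching} if, whenever at most two components of $\cC\setminus B$ are deleted from $\cC$, the weight that is left is at least $v$. With unit weights this says that $R_2(B)\ge v$.

\begin{lemma}\label{lem:pack}
If the total weight is $w$, then a family of disjoint $v$-branching sets has at most $2w/v$ members.
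\end{lemma}

\begin{proof}
Extend spanning trees of the members to a spanning tree of $\cC$. Contract each member to a marked node, adding up the weights, and root the resulting tree. Each component obtained by removing a marked node $B$ from the tree lies within a component of $\cC\setminus B$. Hence the subtree of a marked node has weight at least $v$, and it outweighs the subtree of each child by at least $v$.

Call a subtree heavy if its weight is at least $v$. Only heavy subtrees contain marked nodes. We show by induction that a heavy subtree of weight $x$ contains at most $2x/v-1$ of them. If its root has no heavy child subtree, there is at most one. If the root has two or more, we add their bounds and add $1$. If it has exactly one, then either the root is unmarked or that child subtree has weight at most $x-v$, and the bound follows in both cases.
\end{proof}

\subsection{Explored sets}\label{sec:explored}

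Fix a nonempty connected set $B$ of vertices of a triangulation, and a set $U\subseteq V\setminus B$. Color $B$ black, color $V\setminus(B\cup U)$ white, and color $U$ independently and uniformly. This is the conditional law of percolation after any exploration whose revealed black vertices form the set $B$.

A \textit{piece} is a cluster of the graph induced on $U$ that is adjacent to $B$. The black cluster $\cC$ of $B$ consists of $B$ and the black pieces, which are the components of $\cC\setminus B$. We write $R_k=R_k(B)$.

The first estimate says that if all but a few pieces are likely to be small, then there is a definite chance that all of them are small. We use Harris' inequality \cite{Harris}: under a product measure, decreasing events are positively correlated.

\begin{prop}\label{prop:key}
If $\P(R_k\le v)\ge2/3$, then $\P(|\cC|\le(4k+1)v)\ge(32k)^{-4k}$.
\end{prop}

\begin{proof}
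The hypothesis implies $|B|\le v$. Contract a spanning tree of $B$ to a point. List the edges from $B$ to $U$ in their cyclic order around this point, and let $u_1,\dots,u_q$ be their endpoints in $U$. By the Jordan curve theorem, two distinct pieces $P,P'$ cannot occur in this list in the order $P,P',P,P'$.

For an interval $I\subseteq\{1,\dots,q\}$, let $M(I)$ be the total size of the black pieces that meet $\{u_i:i\in I\}$, and define $M'(I)$ in the same way for white. The variable $M(I)$ is increasing in the set of black vertices. Put $\eta=1/(16k)$. Working from left to right, repeatedly cut off the shortest interval $I$ with $\P(M(I)\le v)\le\eta$, for as long as this is possible.

We claim that fewer than $4k$ intervals are cut off. Otherwise let $I_1,\dots,I_{4k}$ be the first ones. By the symmetry between the colors in $U$, with probability at least $3/4$ we have $M(I_j)>v$ for all odd $j$ and $M'(I_j)>v$ for all even $j$. By the hypothesis and the same symmetry, with probability at least $1/3$, for each color the pieces other than the $k$ largest have total size at most $v$. Some coloring has both properties. In that coloring each $I_j$ meets one of the $k$ largest pieces of the color given by the parity of $j$. We obtain a word of length $4k$ in at most $2k$ letters, with neighboring letters distinct and no subsequence $P,P',P,P'$. Such a word in $r$ letters has length at most $2r-1$ \cite{DS}, which is a contradiction.

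Including the leftover interval, we have partitioned $\{1,\dots,q\}$ into at most $4k$ intervals. The leftover interval satisfies $\P(M(I)\le v)>\eta$. If $I$ was cut off and $i$ is its last element, then by minimality and Harris' inequality,
\[
\P(M(I)\le v)\ge\P\big(M(I\setminus\{i\})\le v,\ u_i\text{ is white}\big)\ge\eta/2 .
\]
By Harris' inequality again, $M(I)\le v$ holds for all the intervals with probability at least $(\eta/2)^{4k}$. In that case $|\cC|\le|B|+4kv\le(4k+1)v$.
\end{proof}

The second estimate is needed only for interfaces. An event occurs \textit{$t$ times disjointly} if there are $t$ disjoint sets of vertices such that the colors on each set alone force the event. By Reimer's inequality \cite{Reimer}, under a product measure this has probability at most the $t$th power of the probability of the event.

\begin{prop}\label{prop:conc}
Let $\lambda$ be a positive integer. If $\P(R_k\le v)\ge8\chi/\lambda$, then $\P(R_{\lambda k}\le\lambda v)\ge9/10$.
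\end{prop}

\begin{proof}
We have $|B|\le v$ and $\lambda\ge8\chi$. Put $t=\lfloor\lambda/(2\chi)\rfloor\ge3\lambda/(8\chi)$, and suppose that $R_{\lambda k}>\lambda v$. Then the black pieces other than the $\chi t(k+1)$ largest have total size greater than $\chi tv$.

Contract the black pieces and apply Lemma~\ref{lem:planar}(b), with $Y$ the set of their neighbors in $U$. In some class, the pieces other than the $t(k+1)$ largest have total size greater than $tv$. Deal the pieces of this class, in decreasing order of size, cyclically into $t$ families. The $l$th piece of any family is at least as large as each piece dealt in round $l+1$. So in each family the pieces other than the $k$ largest have total size greater than $v$.

The colors of the pieces of a family and of their neighbors in $U$ force $R_k>v$, and these sets of vertices are disjoint for different families. Hence
\[
\P(R_{\lambda k}>\lambda v)\le\P(R_k>v)^t\le(1-8\chi/\lambda)^t\le e^{-3}<1/10 .\qedhere
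\]
\end{proof}

\section{Interfaces}\label{sec:interface}

\subsection{Statement}

\begin{theorem}\label{thm:interface}
For each $\Delta$ there are $a>0$ and $C<\infty$ with the following property. In any triangulation with degrees at most $\Delta$, a uniformly random edge $e$, independent of the coloring, satisfies
\[
\P(L(e)\ge m)\le Cm^{-a}\qquad\text{for all }m\ge1 .
\]
\end{theorem}

\begin{remark}
Some condition on the degrees is needed. Join each vertex of a long cycle to two poles. With probability $1/2$ the poles have different colors, and then one interface passes by every vertex of the cycle.
\end{remark}

\subsection{Segments}

If $L(e)\ge m$, the \textit{segment} $\gamma_m(e)$ is the sequence $e,\tau e,\dots,\tau^{m-1}e$. The black endpoints of these edges form a connected set $B$ in a cluster $\cC$, and we write $R_k(\gamma_m(e))$ for $R_k(B)$. Whether a given sequence of edges is a segment depends only on the colors of their endpoints. So given the segment and these colors, we are in the setting of Section~\ref{sec:explored}.

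Segments that have no edge in common can be drawn as disjoint curves through the midpoints of their edges. Joining each curve to its black vertices by half-edges gives a planar bipartite graph. By Lemma~\ref{lem:planar}(b), any family of edge-disjoint segments can therefore be split into $\chi$ classes, in each of which the sets $B$ are disjoint.

\begin{lemma}\label{lem:segments}
The following hold for every coloring.

\textup{(a)} For a black cluster $\cC$ and $v>0$, at most $4\chi m|\cC|/v$ segments of length $m$ along $\cC$ have $R_2\ge v$.

\textup{(b)} Cut a segment $\gamma$ into consecutive subsegments. For integers $j,k\ge1$, at most $2\chi k/j$ of the subsegments $\gamma'$ have $R_{j+1}(\gamma')>R_k(\gamma)$.
\end{lemma}

\begin{proof}
(a) A segment of length $m$ shares an edge with at most $2m-2$ others. So the segments can be split into $2m$ edge-disjoint families, and then into $2m\chi$ classes as above. Apply Lemma~\ref{lem:pack} with unit weights to each class.

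(b) Let $B$ and $B'$ be the black sets of $\gamma$ and $\gamma'$. Give weight $1$ to one vertex in each of the $k$ largest components of $\cC\setminus B$, and weight $0$ to all other vertices. Each of these components lies in one component of $\cC\setminus B'$. If $B'$ is not $j$-branching, then two components of $\cC\setminus B'$ contain all but at most $j-1$ of them. So $j+1$ components contain all of them, and $R_{j+1}(\gamma')\le R_k(\gamma)$. By Lemma~\ref{lem:pack}, each of the $\chi$ classes contains at most $2k/j$ subsegments for which $B'$ is $j$-branching.
\end{proof}

\subsection{Length and volume}

Let $e$ be uniform and write $L=L(e)$. In this subsection $m,k,\lambda,T$, and $K$, with or without subscripts, denote powers of $2$. For $0<a\le1/4$ define
\[
\Phi_k(m)=\E\big[R_k(\gamma_m(e))^{-a};\,L\ge m\big],\qquad
\Phi(m)=\sum_{k=2,4,8,\dots}k^{-1/2}\,\Phi_k(m).
\]
The integrands are nonincreasing in $m$, the quantity $\Phi_k$ is nondecreasing in $k$, and $\Phi\le3$. Since $\tau$ permutes the edges, replacing $e$ by $\tau e$ preserves the joint law of the edge and the coloring. So if $\gamma^1,\dots,\gamma^T$ are the $T$ equal subsegments of $\gamma_m(e)$, then
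\begin{equation}\label{eq:stationary}
\Phi_k(m/T)\ge\E\Big[\frac1T\sum_{i=1}^TR_k(\gamma^i)^{-a};\,L\ge m\Big].
\end{equation}

The function $\Phi$ decreases when interfaces close up and when remainders grow. The next proposition shows that if $\Phi$ is almost constant over a long range of lengths, then remainders must be growing very quickly.

\begin{prop}\label{prop:dichotomy}
There are $T$, $K_0$, $\delta>0$, and $c_*>0$, depending only on $\Delta$, such that for all $0<a\le1/4$, $K\ge K_0$, and $m\ge T$, either
\[
\Phi(Km)<(1-\delta)\Phi(m)
\qquad\text{or}\qquad
\Phi(m/T)\ge\min\{2,\,1+c_*a\log K\}\,\Phi(m).
\]
\end{prop}

\begin{proof}
All constants in this proof depend only on $\Delta$. Put $k_0=2^9\chi$. We will choose $T\ge k_0$, and we may assume that
\begin{equation}\label{eq:slow}
\Phi(Km)\ge(1-\delta)\Phi(m),\qquad\Phi(m/T)\le2\Phi(m).
\end{equation}
Write $\gamma=\gamma_m(e)$ and $R_k=R_k(\gamma)$. All expectations below are restricted to $\{L\ge m\}$. Let $\mu_k$ be the least $v$ with $\P(R_k\le v\mid\gamma)\ge2/3$. Then
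\begin{equation}\label{eq:quantile}
\E[\mu_k^{-a}]\le\tfrac32\Phi_k(m)\le\tfrac32k^{1/2}\Phi(m),
\qquad \P(R_k\ge\mu_k\mid\gamma)\ge\tfrac13 .
\end{equation}

\medskip\noindent\textit{Step 1: large $k$ contribute little.}
Let $k\ge k_0$ and cut $\gamma$ into $k_0$ equal subsegments. By Lemma~\ref{lem:segments}(b) with $j=k/128$, at least half of them satisfy $R_{k/64}(\gamma')\le R_k$. By \eqref{eq:stationary}, $\Phi_k(m)\le2\Phi_{k/64}(m/k_0)$. Therefore
\[
\sum_{k\ge k_0}k^{-1/2}\Phi_k(m)\le\tfrac14\Phi(m/k_0)\le\tfrac12\Phi(m).
\]
The remaining terms of $\Phi(m)$ sum to at most $3\Phi_{k_0}(m)$, so $\Phi_{k_0}(m)\ge\Phi(m)/6$.

\medskip\noindent\textit{Step 2: unusually small remainders contribute little.}
The numbers $v_\lambda=\m u_{\lambda k_0}/\lambda$ decrease to $0$ as $\lambda\to\infty$. Proposition~\ref{prop:conc} gives $\P(R_{k_0}<v_\lambda\mid\gamma)\le8\chi/\lambda$, since otherwise $\mu_{\lambda k_0}\le\lambda v$ for some $v<v_\lambda$. Splitting according to the interval $[v_{2\lambda},v_\lambda)$ that contains $R_{k_0}$, we get for any $\lambda_0$
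\[
\E[R_{k_0}^{-a}\mid\gamma]\le v_{\lambda_0}^{-a}+\sum_{\lambda\ge\lambda_0}\frac{8\chi}{\lambda}\,v_{2\lambda}^{-a}.
\]
By \eqref{eq:quantile} and $a\le1/4$, we have $\E[v_{2\lambda}^{-a}]\le\frac32(2\lambda)^{3/4}k_0^{1/2}\Phi(m)$. Fix $\lambda_0$ so large that the sum has expectation at most $\Phi(m)/12$. Put $k_1=\lambda_0k_0$ and $\mu=\mu_{k_1}$. Then Step 1 gives
\begin{equation}\label{eq:mu}
\E[\mu^{-a}]\ge c_1\Phi(m),\qquad c_1=\lambda_0^{-1/4}/12 .
\end{equation}

\medskip\noindent\textit{Step 3: remainders are often much smaller than $\mu$.}
By Proposition~\ref{prop:key}, there are constants $A\ge1$ and $c_2>0$ such that
\[
\P(|\cC|\le A\mu\mid\gamma)\ge c_2 .
\]
Consider the event $X=\{L<Km\}\cup\{R_2\ge|\cC|/\sqrt K\}$. Since $R_2\le|\cC|$ and the integrands of $\Phi$ are monotone in $m$, \eqref{eq:slow} gives
\[
\E[|\cC|^{-a};\,L<Km]\le\sqrt2\,\big(\Phi(m)-\Phi(Km)\big)\le\sqrt2\,\delta\,\Phi(m).
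\]
A cluster that has an interface of length at least $Km$ has at least $Km$ segments of length $m$. By Lemma~\ref{lem:segments}(a), at most $4\chi m\sqrt K$ of its segments have $R_2\ge|\cC|/\sqrt K$. Summing over such clusters,
\[
\E\big[|\cC|^{-a};\,L\ge Km,\ R_2\ge|\cC|/\sqrt K\big]
\le\frac{4\chi}{\sqrt K}\,\E[|\cC|^{-a}]\le\frac{4\sqrt2\,\chi}{\sqrt K}\,\Phi(m).
\]
Call $\gamma$ \textit{good} if $\P(X\cap\{|\cC|\le A\mu\}\mid\gamma)\le c_2/2$. If $\gamma$ is not good, then $\E[|\cC|^{-a};X\mid\gamma]\ge c_2\mu^{-a}/(2A)$. So if $\delta$ is small enough and $K_0$ is large enough, the last two displays and \eqref{eq:mu} imply
\begin{equation}\label{eq:good}
\E[\mu^{-a};\,\gamma\text{ is good}]\ge\tfrac12c_1\Phi(m).
\end{equation}

For good $\gamma$ we have $\P(R_2\le A\mu/\sqrt K\mid\gamma)\ge c_2/2$. Fix $\lambda_1\ge16\chi/c_2$ and require $K_0\ge(\lambda_1A)^4$. Proposition~\ref{prop:conc} gives $\P(R_{2\lambda_1}\le\mu K^{-1/4}\mid\gamma)\ge9/10$. Together with \eqref{eq:quantile}, this shows that for good $\gamma$,
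\begin{equation}\label{eq:gap}
\P\big(R_{k_1}\ge\mu,\ R_{2\lambda_1}\le\mu K^{-1/4}\ \big|\ \gamma\big)\ge\tfrac15 .
\end{equation}

\medskip\noindent\textit{Step 4: passing to subsegments.}
Let $T=\max\{k_0,8\chi\lambda_1\}$. By Lemma~\ref{lem:segments}(b) with $j=1$, at least half of $\gamma^1,\dots,\gamma^T$ satisfy $R_{k_1}(\gamma^i)\le R_2(\gamma^i)\le R_{2\lambda_1}$. On the event in \eqref{eq:gap}, each of these has
\[
R_{k_1}(\gamma^i)^{-a}-R_{k_1}^{-a}\ge(K^{a/4}-1)\mu^{-a}\ge\tfrac14(a\log K)\,\mu^{-a}.
\]
The left side is always nonnegative. So \eqref{eq:stationary}, \eqref{eq:good}, and \eqref{eq:gap} give
\[
\Phi_{k_1}(m/T)-\Phi_{k_1}(m)\ge\frac{c_1}{80}(a\log K)\,\Phi(m).
\]
The other terms of $\Phi(m/T)-\Phi(m)$ are nonnegative. The second alternative thus holds with $c_*=c_1k_1^{-1/2}/80$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interface}]
Choose $K=T^J\ge K_0$ with $c_*\log K\ge12\log T$. Then choose $0<a\le1/4$ so small that $T^{6a}\le2$ and $K^{-6a}\ge1-\delta$. Since $e^x\le1+2x$ on $[0,1]$, the second alternative in Proposition~\ref{prop:dichotomy} implies $\Phi(m/T)\ge T^{6a}\Phi(m)$.

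The graph is finite, so $\Psi(m)=m^{3a}\Phi(m)$ has a positive maximum over the powers of $2$, say at $m_*$. Suppose that $m_*\ge K^2T$, and put $m_i=m_*/(KT^i)$ for $0\le i\le J+1$. If the first alternative holds at some $m_i$ with $i\le J$, then $\Phi(m_i)>\Phi(m_*)/(1-\delta)$, and so
\[
\Psi(m_i)>K^{-6a}(1-\delta)^{-1}\Psi(m_*)\ge\Psi(m_*).
\]
Otherwise the second alternative holds at each of $m_0,\dots,m_J$. Then $\Phi(m_{J+1})\ge(KT)^{6a}\Phi(m_*)$, and so $\Psi(m_{J+1})\ge T^{3a}\Psi(m_*)$. Both cases contradict maximality. Hence $m_*<K^2T$, and $\Phi(m)\le3(K^2T)^{3a}m^{-3a}$ for every power of two $m$.

Summing Lemma~\ref{lem:segments}(a) over all clusters, and using that there are at least $N$ edges, gives $\P(L\ge m,\ R_2(\gamma_m(e))\ge m^2)\le4\chi/m$. Therefore
\[
\P(L\ge m)\le4\chi/m+m^{2a}\Phi_2(m)\le Cm^{-a}.
\]
The bound for other values of $m$ follows by monotonicity.
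\end{proof}

\section{Clusters}\label{sec:cluster}

\subsection{Statement}

In this section $c$ and $C$ denote positive absolute constants, which may change from line to line.

\begin{theorem}\label{thm:cluster}
In any finite planar graph with $N\ge3$ vertices and degrees at most $\Delta$, a uniformly random vertex $o$, independent of the coloring, satisfies
\[
\P(|\cC(o)|\ge n)\le Cn^{-c/\log(\Delta\log n)}\qquad\text{for all }n\ge3 .
\]
Moreover, with $\kappa=c/\log(\Delta\log N)$, the probability that some black cluster has at least $N^{1-\kappa}$ vertices is at most $CN^{-\kappa}$.
\end{theorem}

By monotonicity the same bounds hold for all $p\le1/2$.

\begin{remark}
Take a complete $(\Delta-1)$-ary tree of depth $h$, with $\Delta\ge5$. By the second moment method, the black cluster of the root has at least $n=\frac14((\Delta-1)/2)^h$ vertices with probability at least $c$. By Harris' inequality, $\P(|\cC(o)|\ge n)\ge c\,2^{-h}$. So the exponent in Theorem~\ref{thm:cluster} cannot be improved beyond order $1/\log\Delta$.
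\end{remark}

\subsection{Clusters are shallow}

Consider a triangulation. Say that two black vertices are \textit{linked} if they are adjacent, or if they are endpoints of edges crossed by the same interface. By Lemma~\ref{lem:planar}(a), two vertices of a black cluster that are adjacent to the same white cluster are linked.

\begin{lemma}\label{lem:depth}
For any vertices $u,v$ and any integer $D\ge1$, the probability that $u$ and $v$ lie in the same black cluster but cannot be joined by a chain of at most $D$ links is at most $2^{-D}$.
\end{lemma}

\begin{proof}
Assume that $u\ne v$ and that $u$ is black. We define decreasing connected sets $W_j\ni v$ with connected complements. At stage $j$ the colors outside $W_j$ have been revealed. Let $\Gamma_j$ be the set of vertices outside $W_j$ that are adjacent to it. By Lemma~\ref{lem:planar}(a), $\Gamma_j$ is connected. We start with the component $W_0$ of $v$ in $V\setminus\{u\}$, so $\Gamma_0=\{u\}$.

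Let $Z_j\subseteq W_j$ consist of the neighbors of $\Gamma_j$ in $W_j$, the white clusters of $W_j$ that contain such a neighbor, and the neighbors in $W_j$ of these clusters. If $v\in Z_j$, stop. Otherwise let $W_{j+1}$ be the component of $v$ in $W_j\setminus Z_j$. Its complement is connected, and the event $\{W_{j+1}=W\}$ is determined by the colors outside $W$. The set $\Gamma_{j+1}$ lies in $Z_j$ and separates $v$ from $\Gamma_j$. It is black, because a white vertex of $Z_j$ has no neighbor in $W_j\setminus Z_j$.

Let $E_j$ be the event that $v\notin Z_j$ and some black path in $W_j$ joins $\Gamma_{j+1}$ to a neighbor of $\Gamma_j$. By starting the path at its last visit to $\Gamma_{j+1}$, we see that $E_j$ is determined at stage $j+1$. Let $E_j'$ be the image of $E_j$ under reversal of the colors in $W_j$. On $E_j'$, the construction with the colors exchanged gives a white set $\Gamma'$ in place of $\Gamma_{j+1}$.

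These two events are disjoint. If both held, we could follow a path from $v$ towards $\Gamma_j$ until it first meets $\Gamma_{j+1}\cup\Gamma'$, say in $\Gamma_{j+1}$. We could then continue within $\Gamma_{j+1}$ and along the black path, and so reach $\Gamma_j$ without meeting $\Gamma'$. This is impossible. By symmetry, $E_j$ has conditional probability at most $1/2$ at stage $j$.

Now suppose that $u$ and $v$ lie in the same black cluster $\cC$. Then $E_j$ holds and $\Gamma_{j+1}\subseteq\cC$ at every stage at which we do not stop. Every vertex of $\cC\cap Z_j$ is linked to a vertex of $\Gamma_j$. So if we stop at stage $j$, then $j+1$ links join $u$ to $v$. If $D$ links do not suffice, then $E_0,\dots,E_{D-1}$ all occur, which has probability at most $2^{-D}$.
\end{proof}

Put $D=\lceil4\log_2N\rceil$. Call a coloring \textit{shallow} if any two vertices of the same black cluster are joined by at most $D$ links. By Lemma~\ref{lem:depth}, the coloring is shallow with probability at least $1-N^{-2}$.

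\begin{lemma}\label{lem:separator}
In a shallow coloring, for each black cluster $\cC$ and each $r\ge1$, there is a set $H\subseteq\cC$ with $|H|\le7D|\cC|/r$ such that every component of $\cC\setminus H$ has at most $r$ vertices.
\end{lemma}

\begin{proof}
Contract each component of $V\setminus\cC$ to a point. Linked vertices are then at distance at most $2$, so we obtain a planar graph that contains $\cC$ and has radius at most $2D+1$. A planar graph of radius $d$ has tree-width at most $3d+1$ \cite{RS}. So $\cC$ has a rooted tree decomposition whose bags have at most $6D+5\le7D$ vertices.

While more than $r$ vertices remain, choose a lowest node whose subtree contains more than $r$ remaining vertices in its bags. Add the bag of this node to $H$, and discard all the vertices in the bags of its subtree. This happens at most $|\cC|/r$ times. The vertices that are discarded in one round and are not in $H$ fall into one group for each child, with at most $r$ vertices in each. The set $H$ separates each group from all other vertices.
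\end{proof}

\subsection{A walk along the interfaces}

The next lemma provides the substitute for a segment of a peano curve. The explored set is large, yet no vertex is reached from too many starting points.

\begin{lemma}\label{lem:walk}
For each $s\ge1$ there is a randomized exploration, started at a uniform vertex $o$, whose revealed black vertices form a connected set $B$. This set contains $o$ if $o$ is black, and is empty otherwise. Given any shallow coloring,

\textup{(a)} $|B|\ge\min\{s,|\cC(o)|\}$ with probability at least $1-N^{-2}$;

\textup{(b)} each vertex belongs to $B$ with probability at most $\Lambda s/N$, where $\Lambda=C\Delta^2\log^5N$.
\end{lemma}

\begin{proof}
If $o$ is white, stop. Otherwise run the following continuous-time walk on $\cC(o)$, starting from $o$. From a vertex $x$, it crosses each edge leading to a black neighbor at rate $1$. In addition, for each bichromatic edge $e$ at $x$ and each integer $k$ with $1\le|k|\le3N$, it jumps to the black endpoint of $\tau^ke$ at rate $k^{-2}$. The rates are symmetric, so counting measure is stationary. The total rate at a vertex is at most $4\Delta$.

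Reveal each visited vertex and its neighbors. During a jump, also reveal the endpoints of $e,\dots,\tau^ke$. This information suffices to run the walk, and the revealed black vertices form a connected set.

We first bound effective resistances, with the rates as conductances. Consider $\{0,\dots,d\}$ with conductance $(i-j)^{-2}$ between $i$ and $j$, and let $2^J\le d<2^{J+1}$. List the integer intervals $[0,2^j)$ for $j=0,\dots,J$, followed by $(d-2^j,d]$ for $j=J,\dots,0$. Consecutive intervals $I,I'$ satisfy $\operatorname{diam}(I\cup I')^2\le4|I||I'|$. So sending $1/(|I||I'|)$ from each point of $I$ to each point of $I'$ gives a flow of energy at most $4$. The sum of these flows is a unit flow from $0$ to $d$ of energy at most $4(2J+1)^2$.

If $d<L(e)$, then sending $i$ to the black endpoint of $\tau^ie$ maps this network into ours, with distinct edges going to distinct edges. Identifying vertices and adding edges cannot increase resistance. So linked vertices have resistance at most $C\log^2N$ between them. In a shallow coloring, any two vertices of a cluster have resistance at most $\rho=C\log^3N$ between them.

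Stop the walk at time $t=4s\rho\log N$. Starting from $x$, the time spent at $x$ before the first visit to $y$ is exponential, with mean equal to the resistance between $x$ and $y$; see \cite[Chapter~2]{LP}. By a union bound, with probability at least $1-N^{-2}$ the walk spends less than $4\rho\log N$ at each vertex before it has visited the whole cluster. In that case, by time $t$ it has visited either the whole cluster or at least $s$ vertices. This proves (a).

For (b), fix a black vertex $z$. By stationarity, the expected number of visits to $z$ and its neighbors is at most $(\Delta+1)(1+4\Delta t)/N$. For each $k$, a given edge is passed by the jumps from at most $|k|+1$ edges $e$. So the expected number of jumps that pass an edge at $z$ is at most
\[
\frac{\Delta t}{N}\sum_{1\le|k|\le3N}\frac{|k|+1}{k^2}\le\frac{C\Delta t\log N}{N}.
\]
Since $t\le Cs\log^4N$, this proves (b).
\end{proof}

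\subsection{One scale at a time}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
We begin with a triangulation. Write $\theta(s)=\P(|\cC(o)|\ge s)$. For $s\ge1$ set
\[
\eps=2^{-48},\qquad r=28D\Lambda s/\eps,\qquad v=8r/\eps,\qquad K=10v/s .
\]
The ratio $K$ does not depend on $s$, and $K\le(\Delta\log N)^C$. Run the exploration of Lemma~\ref{lem:walk}.

Fix a shallow coloring and a black cluster $\cC$, and take $H$ from Lemma~\ref{lem:separator}. The probability that $B$ meets $H$ is at most $|H|\Lambda s/N\le\eps|\cC|/(4N)$. If $o\in\cC$ and $B$ misses $H$, then $B$ lies in a component of $\cC\setminus H$. By Lemma~\ref{lem:pack}, at most $2|\cC|/v$ of these components contain a connected set whose remainder $R_2$ in $\cC$ exceeds $v$. Together they have at most $2r|\cC|/v=\eps|\cC|/4$ vertices. Summing over the clusters of size at least $Ks$, and then averaging over colorings, we get
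\begin{equation}\label{eq:rare}
\P\big(|\cC(o)|\ge Ks,\ R_2(B)>v\big)\le\tfrac\eps2\,\theta(Ks)+N^{-2}.
\end{equation}

Now condition on the exploration instead. If $B$ is nonempty, we are in the setting of Section~\ref{sec:explored}. By Proposition~\ref{prop:key} with $k=2$, the event
\[
\{R_2(B)>v\}\cup\{|\cC(o)|\le9v\}
\]
has conditional probability at least $\eps$. The event $\{|B|\ge s\}$ is determined by the exploration, implies $|\cC(o)|\ge s$, and has probability at least $\theta(s)-2N^{-2}$. Since $9v<Ks$, \eqref{eq:rare} gives
\[
\eps\big(\theta(s)-2N^{-2}\big)\le\theta(s)-\theta(Ks)+\tfrac\eps2\,\theta(Ks)+N^{-2}.
\]
Hence $\theta(Ks)\le(1-\eps/2)\theta(s)+CN^{-2}$. Iterating from $s=1$, and using that $\theta(n)=0$ for $n>N$, we obtain
\begin{equation}\label{eq:global}
\theta(n)\le Cn^{-c/\log(\Delta\log N)}\qquad(n\ge1).
\end{equation}

Next consider a connected simple planar graph with $N\ge3$ vertices. In each face with $q$ corners, draw a cycle of $q$ new vertices, and join the $i$th new vertex to the $i$th and $(i+1)$st corners. Triangulate the inside of the new cycle in a zigzag. The result is a triangulation with at most $7N$ vertices and degrees at most $3\Delta$. Adding vertices and edges can only enlarge clusters. So \eqref{eq:global} holds for the original graph, with other constants.

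Finally consider any finite planar graph, which we may take to be simple. By the separator theorem in the form of \cite{LT}, for each $M\ge1$ there is a set $X$ of at most $CN/\sqrt M$ vertices whose removal leaves components of size at most $M$. Take $M=(\Delta n)^4$. Suppose that a vertex has a black cluster of size at least $n$, but no longer does once $X$ is removed. Then it lies in $X$, or in a cluster of the remaining graph that is adjacent to $X$ and has fewer than $n$ vertices. There are at most $|X|(1+\Delta n)\le CN/n$ such vertices. Applying \eqref{eq:global} to each component with at least $n$ vertices gives
\[
\P(|\cC(o)|\ge n)\le C/n+Cn^{-c/\log(\Delta\log M)}.
\]
Since $\log(\Delta\log M)\le C\log(\Delta\log n)$, this proves the first assertion.

The expected number of black clusters of size at least $n$ is at most $(N/n)\,\P(|\cC(o)|\ge n)$. The second assertion follows by taking $n=N^{1-\kappa}$ and decreasing $c$.
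\end{proof}

\section{Random planar maps}\label{sec:maps}

The events $\{L(e)\ge m\}$ and $\{|\cC(o)|\ge n\}$ depend only on a bounded neighborhood of the root. So the tail bounds in Theorems~\ref{thm:interface} and~\ref{thm:cluster} pass to local limits of uniformly rooted finite triangulations and planar graphs with degrees at most $\Delta$.

Natural random triangulations usually have maximum degree of order $\log N$, which costs nothing further in the second assertion of Theorem~\ref{thm:cluster}. We record one case. A \textit{bipolar orientation} is an acyclic orientation with a single source and a single sink.

\begin{corollary}\label{cor:bipolar}
Choose uniformly a bipolar-oriented triangulation of the sphere with $3n$ edges and marked adjacent poles, and color its vertices independently and uniformly. With probability tending to $1$, every cluster has at most $n^{1-c/\log\log n}$ vertices.
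\end{corollary}

\begin{proof}
We use the following facts from \cite[Sections~2.2 and~3]{KMSW}. These maps correspond bijectively to quadrant walks of length $3n$ from the origin to itself, with steps $(1,-1)$, $(-1,0)$, and $(0,1)$. Their number is
\[
\frac{2\,(3n)!}{n!\,(n+1)!\,(n+2)!}\ge c\,3^{3n}n^{-4}.
\]
When the steps are independent and uniform, the frontier chain of \cite[Section~3.2]{KMSW} bounds the in-degree and the out-degree of each vertex that it follows by geometric variables of mean $3$.

Take a union bound over the two initial vertices and the steps at which a vertex may be created, and divide by the probability of the conditioning. This shows that some degree exceeds $2k$ with probability at most $Cn^5(2/3)^k$. So the maximum degree is at most $C\log n$ with probability tending to $1$. The map has $n+2$ vertices, and we apply Theorem~\ref{thm:cluster} to each color.
\end{proof}

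\section{Open questions}

We expect that for fixed $\Delta$ the cluster size has a power-law bound, as the interface length does. The factor $\log\log n$ comes from the logarithms in Lemmas~\ref{lem:separator} and~\ref{lem:walk}. It would also be interesting to remove this factor from Corollary~\ref{cor:bipolar}, which would require more information about the map than its maximum degree.

One can ask the same questions for the loops of a uniform meandric system, whose sizes are conjectured to obey power laws \cite{BGP}. That model has a symmetry between the colors, but it is not a product measure on a fixed graph, so Proposition~\ref{prop:key} does not apply to it.

\end{document}
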